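\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[textheight=8.9in, textwidth=6.9in]{geometry}
\allowdisplaybreaks

\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\theoremstyle{definition}
\newtheorem*{example*}{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
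\newcommand{\calU}{\mathcal{U}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\pmat}[1]{\begin{pmatrix}#1\end{pmatrix}}
\newcommand{\smat}[1]{\bigl(\begin{smallmatrix}#1\end{smallmatrix}\bigr)}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}

\title{Singular moduli modulo $p^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Apart from one term, the Eichler--Selberg relations at a prime $p$ are sums over the canonical lifts of the ordinary elliptic curves over $\F_p$. These singular moduli form a subset of $\Z_p$ that is analogous to the set of $(p-1)$st roots of unity. We prove a theorem of Andr\'e--Oort type for them modulo $p^2$. An irreducible congruence in $n$ variables has $O(p^{n-7/6})$ solutions, uniformly in its coefficients, unless it is a modular equation or it fixes a coordinate. The trivial bound is $O(p^{n-1})$. This is a modular counterpart of the estimate of Mit'kin and Heath-Brown that underlies the bound for Heilbronn's exponential sum. We deduce that almost all small multiples of these singular moduli are equidistributed modulo $p^2$, and that companion forms are rare in short intervals of every non-isotrivial family of elliptic curves.
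\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

A \emph{singular modulus} is a value of Klein's function
$$
j(\tau)=q^{-1}+744+196884q+\cdots \qquad (q\coloneqq e^{2\pi i\tau})
$$
at the root $\alpha_Q$, in the upper half-plane, of a positive definite integral binary quadratic form $Q$. Write $\mathcal{Q}_d$ for the set of such forms of discriminant $-d$, and $j_m(\tau)=q^{-m}+\sum_{n\ge1}c_m(n)q^n$ for the Hecke system of polynomials in $j(\tau)$. Zagier's trace $\bt_m(d)$ is the weighted sum of $j_m(\alpha_Q)$ over the classes in $\mathcal{Q}_d$, suitably extended to $d\le0$ (see \cite{Zagier}). Deng, Matsusaka, and Ono \cite{DMO} showed that these traces satisfy analogues of the Eichler--Selberg trace formula. At a prime $p$, the simplest of their relations reads
\begin{equation}\label{eq:ES}
\sum_{r\in\Z}\bt_m(4p-r^2)=p\sum_{\kappa\mid m}\sum_{0<r<\kappa}\frac{\kappa}{r(\kappa-r)}\,c_{r(\kappa-r)}(p).
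\end{equation}

As $m$ varies, \eqref{eq:ES} gives all moments of one finite set of singular moduli. Here we study how the individual members of this set are distributed $p$-adically. Throughout, $p\ge5$ is prime. Omitting the term $r=0$, we put
$$
\calS_p\coloneqq\{j(\alpha_Q)\ :\ Q\in\mathcal{Q}_{4p-r^2},\ 0<r<2\sqrt p\}.
$$
This set is stable under $\Gal(\ov\Q/\Q)$, and so it is a well-defined subset of $\ov\Q_p$. By Deuring's theory \cite[Ch.~13]{Lang}, it lies in $\Z_p$, and reduction modulo $p$ maps it bijectively onto the set of ordinary $j$-invariants in $\F_p$. Its elements are the $j$-invariants of the \emph{canonical lifts}, and we have $\#\calS_p=p-O(\sqrt p\log p)$. The first $p$-adic digits are therefore understood, and the first real question concerns $\calS_p$ modulo $p^2$.

\begin{example*}
The set $\calS_7$ consists of $0$, $-884736$, $54000$, $-12288000$, and the two roots of the class polynomial $X^2-4834944X+14670139392$. Modulo $49$, these numbers are
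$$
0,\quad 8,\quad 2,\quad 24,\quad 46,\quad 19.
$$
\end{example*}

The model for this question is the group $\calU_p\subset\Z_p$ of $(p-1)$st roots of unity. Heilbronn asked whether it is equidistributed modulo $p^2$. Heath-Brown proved that it is, by means of the following estimate.

\begin{theorem*}[Mit'kin \cite{Mitkin}, Heath-Brown \cite{HB}]
If $p\nmid c$, then the congruence $\zeta_1-\zeta_2\equiv c\pmod{p^2}$ has $O(p^{2/3})$ solutions with $\zeta_1,\zeta_2\in\calU_p$.
\end{theorem*}

To our knowledge, nothing better than the trivial bound $p$ was known for any such congruence in $\calS_p$. Exact algebraic relations among singular moduli are classified by the theorems of Andr\'e \cite{Andre} and Pila \cite{Pila}. Habegger \cite{Habegger} showed that an ordinary CM point which is $p$-adically close enough to a variety lies on it, where the required precision depends on $p$ and on the variety. Herrero, Menares, and Rivera-Letelier \cite{HMR} determined the $p$-adic distribution of singular moduli for fixed $p$ and growing discriminant. These results do not apply when the precision is fixed and $p$ grows. Bounds of Weil type over Galois rings (for example, see \cite{VW}) require a residue field that is large compared with $p$.

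Our main result saves a power of $p$ for every irreducible congruence, apart from the unavoidable exceptions. Let $\Phi_N(X,Y)$ be the modular polynomial of level $N$, where $\Phi_1\coloneqq X-Y$. We call $F\in\Z_p[X_1,\dots,X_n]$ \emph{special modulo $p^2$} if it generates the same ideal of $(\Z/p^2\Z)[X_1,\dots,X_n]$ as some $\Phi_N(X_i,X_l)$ with $i\ne l$, or as some $X_i-\xi$ with $\xi\in\calS_p$. A special polynomial of bounded degree has $(1+o(1))p^{n-1}$ zeros modulo $p^2$ in $\calS_p^n$.

\begin{theorem}\label{thm:main}
Let $n\ge2$, and suppose that $F\in\Z_p[X_1,\dots,X_n]$ has degree at most $d$ and is irreducible modulo $p$. If $F$ is not special modulo $p^2$, then we have
$$
\#\left\{(\xi_1,\dots,\xi_n)\in\calS_p^n\ :\ F(\xi_1,\dots,\xi_n)\equiv0\pmod{p^2}\right\}\ll_{n,d}p^{\,n-1-\frac16}.
$$
\end{theorem}

The implied constant depends neither on $p$ nor on the coefficients of $F$. For congruences that link a singular modulus to a root of unity, there are no exceptions.

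\begin{theorem}\label{thm:mixed}
Suppose that $F\in\Z_p[X,Y]$ has degree at most $d$, and that its reduction modulo $p$ is irreducible and involves both variables. Then we have
$$
\#\left\{(\xi,\zeta)\in\calS_p\times\calU_p\ :\ F(\xi,\zeta)\equiv0\pmod{p^2}\right\}\ll_d p^{5/6}.
$$
\end{theorem}

\begin{example*}
If $p\nmid c$, then each of the congruences $\xi_1\pm\xi_2\equiv c$ and $\xi_1\xi_2\equiv c\pmod{p^2}$ has $O(p^{5/6})$ solutions in $\calS_p$. Theorem~\ref{thm:mixed}, with $F=X-Y-pc$ and any $c\in\Z$, shows that the second Witt coordinate takes each value $O(p^{5/6})$ times on $\calS_p$.
\end{example*}

We give two applications, both of which depend on the uniformity in $F$. The first concerns the analogue of Heilbronn's sum,
$$
T_p(a)\coloneqq\sum_{\xi\in\calS_p}e^{2\pi ia\xi/p^2},
$$
in which each $\xi$ is replaced by an integer congruent to it modulo $p^2$.

\begin{theorem}\label{thm:Heilbronn}
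The following hold with absolute implied constants.

\noindent
1) We have
$$
\sum_{a\bmod p^2}|T_p(a)|^4\ll p^{5-\frac16}.
$$

\noindent
2) Let $0<\varepsilon<1/30$. For all but $O(p^{5/6+5\varepsilon})$ of the $p^2$ residue classes $a$, the numbers $a\xi/p^2$ with $\xi\in\calS_p$ have discrepancy $O(p^{-\varepsilon}\log p)$ modulo $1$.
\end{theorem}

In particular, $a\calS_p$ is equidistributed modulo $p^2$ for almost all $1\le a\le p^{\theta}$, whenever $5/6<\theta\le2$. For an arbitrary set of lifts of $\F_p$, such as $\{0,1,\dots,p-1\}$, this can fail for every $\theta<1$.

\begin{remark*}
Theorem~\ref{thm:Heilbronn} falls short of the full analogue of Heath-Brown's theorem, as we do not prove that $T_p(a)=o(p)$ for any prescribed unit $a$, such as $a=1$. For $\calU_p$, one passes from the fourth moment to an individual sum by using the group law, which $\calS_p$ does not have. We also do not expect the exponent $5/6$ to be optimal.
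\end{remark*}

The second application concerns Galois representations. Let $E/\Q$ be an elliptic curve with good ordinary reduction at $p$. We call $p$ a \emph{companion prime} for $E$ if $E[p]$ is a direct sum of two characters of $\Gal(\ov\Q_p/\Q_p)$. This is the local condition in Gross's theorem on companion forms \cite{Gross}. It depends on $E$ modulo $p^2$, and so counting by congruences only shows that it is rare in intervals that are longer than $p$. We obtain a saving in shorter intervals.

\begin{theorem}\label{thm:companion}
Let $E_t$ be an elliptic curve over $\Q(t)$ with non-constant $j$-invariant, and let $I$ be an interval of length $L$, where $1\le L\le p$. Then we have
$$
\#\{t\in I\cap\Z\ :\ p\text{ is a companion prime for }E_t\}\ll_E L^{1/2}p^{5/12}.
$$
\end{theorem}

The proofs use Stepanov's method \cite{Stepanov}, as in \cite{HB, Mitkin}. In Section~\ref{sec:Frobenius} we recall the Frobenius lift that fixes $\calS_p$ and its differential equation. In Section~\ref{sec:curves} we attach to a plane curve a function $u$ that vanishes at the solutions of the congruence. Such functions go back to Buium \cite{Buium} (see \cite{BP} for modular curves). The degree of $u$ has order $p$, which by itself only gives the trivial bound. However, we find that $u$ is essentially an entry of a matrix in $\SL_2$ that satisfies a linear differential equation of bounded complexity. In Section~\ref{sec:zero} we use $p$-curvature to prove a zero estimate for this matrix, and in Section~\ref{sec:proofs} we prove the theorems.

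\section{The Frobenius lift and its differential equation}\label{sec:Frobenius}

\subsection{The Deligne--Tate map}

Write $p-1=12m+4\delta+6\epsilon$ with $\delta,\epsilon\in\{0,1\}$. The Eisenstein series $E_{p-1}$ has $q$-expansion congruent to $1$ modulo $p$, and it factors as
$$
E_{p-1}=\Delta^mE_4^\delta E_6^\epsilon\cdot S(j),
$$
where $S\in\Z_p[X]$ is monic of degree $m$. The roots of $S$ modulo $p$ are simple, and they are the supersingular invariants other than $0$ and $1728$ (see \cite{KZ}). We require the following standard fact.

\begin{theorem*}[Deligne and Tate, see \cite{Dwork} and {\cite[Ch.~3]{Katz73}}]
There is an element $\phi$ of the ring
$$
(\Z/p^2\Z)\left[X,\frac{1}{X(X-1728)S(X)}\right]
$$
for which $\phi(j(q))\equiv j(q^p)\pmod{p^2}$. If $E/\Z_p$ is an elliptic curve with ordinary reduction and canonical subgroup $C$, and $j(E)\not\equiv0,1728\pmod p$, then $j(E/C)\equiv\phi(j(E))\pmod{p^2}$.
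\end{theorem*}

We write $\phi=X^p+pJ$ with $J\in\F_p(X)$. Since Frobenius lifts to an endomorphism of a canonical lift, we have
\begin{equation}\label{eq:fixed}
\xi\equiv\xi^p+pJ(\xi)\pmod{p^2}
\end{equation}
for all $\xi\in\calS_p$ with $\xi\not\equiv0,1728\pmod p$. The next lemma collects known properties of $J$ (compare \cite{Dwork, Finotti}), and we include the short proof. For a non-zero element $f$ of a differential field, we let
$$
\Sigma(f)\coloneqq\left(\frac{f'}{f}\right)'-\frac12\left(\frac{f'}{f}\right)^2,
$$
which is the Schwarzian derivative of a primitive of $f$. In characteristic $p$, it does not change when $f$ is multiplied by a non-zero $p$th power.

\begin{lemma}\label{lem:J}
If $\lambda\coloneqq J'+X^{p-1}$, then the following are true.

\noindent
1) The rational function $J$ has degree at most $2p$.

\noindent
2) We have $\lambda=\Lambda^2$, where
$$
\Lambda\coloneqq\frac{X^{(p-1-\delta)/3}(X-1728)^{(p-1-2\epsilon)/4}}{S(X)}.
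$$

\noindent
3) We have
$$
\Sigma(\lambda)=\frac{X^2-1968X+2654208}{2X^2(X-1728)^2}.
$$
\end{lemma}

\begin{proof}
By Kronecker's congruence, $\Phi_p=(X^p-Y)(X-Y^p)+pB(X,Y)$ for some $B\in\Z[X,Y]$. Substituting $j(q)$ and $j(q^p)$ gives $J=B(X,X^p)/(X-X^{p^2})$. The finite poles of $J$ are therefore simple, and there are at most $m+2$ of them. By the $q$-expansion, the pole at infinity has order less than $p$. This proves 1).

Applying $D\coloneqq q\frac{\dd}{\dd q}$ to $J(j)\equiv(j(q^p)-j^p)/p$, we find that
$$
\lambda(j)\equiv(Dj)^p/Dj\pmod p.
$$
To obtain 2), we divide $(Dj)^{(p-1)/2}=(-E_4^2E_6/\Delta)^{(p-1)/2}$ by $E_{p-1}$, and use $j=E_4^3/\Delta$ and $j-1728=E_6^2/\Delta$. Finally, the derivation $\dd/\dd j$ preserves $\Z((q))$. With respect to it, $\Sigma(1/Dj)$ is the Schwarzian derivative of $\tau$ as a function of $j$, which is classically given by the right-hand side of 3). Reducing modulo $p$ completes the proof.
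\end{proof}

\begin{example*}
For $p=7$, we have $J=5X^6+3X^5$ and $\lambda=X^4(X+1)^2$. For instance, $3^7+7J(3)\equiv24\pmod{49}$, which is the residue of $-12288000$.
\end{example*}

\subsection{Weights}

The roots of unity fit the same pattern. The elements of $\calU_p$ satisfy \eqref{eq:fixed} with $J=0$, and in this case we have $\lambda=X^{p-1}$, $\Lambda=X^{(p-1)/2}$, and $\Sigma(\lambda)=1/(2X^2)$. We refer to the two sets of data as \emph{modular} and \emph{toric}, respectively.

We attach a weight $w(a)$ to each $a\in\bP^1$. In the modular case we put $w(0)=1/3$, $w(1728)=1/2$, and $w(\infty)=0$. In the toric case we put $w(0)=w(\infty)=0$. All other points have weight $1$. By the formulas for $\Lambda$, in both cases we have
\begin{equation}\label{eq:order}
\left|\ord_a\frac{(\dd X)^{p-1}}{\lambda}-(p-1)(w(a)-1)\right|\le2\qquad(a\in\bP^1(\Fb)).
\end{equation}

\section{Plane curves}\label{sec:curves}

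In this section and the next, implied constants depend only on $d$, and $p$ is sufficiently large in terms of $d$. A bar denotes reduction modulo $p$.

\subsection{Ramification and the modular polynomials}

Let $G\in\Fb[X,Y]$ be an irreducible polynomial of degree at most $d$ that involves both variables. Let $C$ be the smooth projective model of $G=0$, with function field $K=\Fb(x,y)$. Its genus $g$ is $O(1)$, and the maps $x,y:C\to\bP^1$ are separable and tamely ramified. The coordinate $x$ always carries the modular data, which we denote by $J_1,\lambda_1,\Lambda_1,w_1$. The coordinate $y$ carries data $J_2,\lambda_2,\Lambda_2,w_2$ that are either modular or toric. If $e_x(t)$ and $e_y(t)$ are the ramification indices at $t\in C$, then we let
$$
\theta_x(t)\coloneqq e_x(t)\,w_1(x(t))\qquad\text{and}\qquad\theta_y(t)\coloneqq e_y(t)\,w_2(y(t)).
$$
These numbers lie in $\frac16\Z$. The Riemann--Hurwitz formula gives
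\begin{equation}\label{eq:GB}
\sum_{t\in C}(\theta_x(t)-1)=2g-2-\tfrac16\deg x.
\end{equation}

\begin{lemma}\label{lem:angles}
If $\theta_x=\theta_y$, then $y$ is modular, and $G$ is a constant multiple of $\ov\Phi_N$ for some $N\le d$.
\end{lemma}

\begin{proof}
If $y$ is toric, then $\sum_t(\theta_y(t)-1)=2g-2$, which contradicts \eqref{eq:GB}. Hence $y$ is modular.

We first prove the corresponding statement over $\C$. Pull back the hyperbolic metric of the $j$-line by $x$ and $y$, and write the results locally as $\rho_x|\dd z|$ and $\rho_y|\dd z|$. Near a point $t$ with local coordinate $z$, we have $\rho_x\asymp|z|^{\theta_x(t)-1}$ if $\theta_x(t)>0$, and $\rho_x\asymp(|z|\log(1/|z|))^{-1}$ if $\theta_x(t)=0$. Therefore $\varphi\coloneqq\log(\rho_x/\rho_y)$ is a bounded function on the complement of a finite set, and its Laplacian is $\rho_x^2-\rho_y^2$. It follows that $\max(\varphi,0)$ extends to a subharmonic function on $C$, and so it is constant. The constant cannot be positive, since the Laplacian would then be positive. By symmetry, we obtain $\varphi=0$. The two local uniformizations thus differ by some $\gamma\in\SL_2(\R)$, and $G(j(\tau),j(\gamma\tau))=0$ identically. The function $j(\gamma\tau)$ then has finitely many translates under $\SL_2(\Z)$, and so $\gamma$ commensurates $\SL_2(\Z)$. Hence $\gamma$ is a multiple of a primitive integral matrix, of determinant $N$ say, and $G$ is a multiple of $\Phi_N$. Comparing degrees gives $N\le d$.

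Now suppose that there is a counterexample $G_p$ for infinitely many $p$. We view these as points of the projective space over $\Z$ of polynomials of degree at most $d$. Their Zariski closure has an irreducible component $Z$ that dominates $\operatorname{Spec}\Z$, and the $G_p$ on $Z$ are dense in it. By constructibility, the generic polynomial on $Z$ is absolutely irreducible and involves both variables. Over a finite cover of a dense open subset of $Z$, the curves $C$ form a smooth family. We may also assume that the ramification points of $x$ and $y$ and the preimages of $0$, $1728$, and $\infty$ form disjoint sections, along which $\theta_x$ and $\theta_y$ are constant. Hence $\theta_x=\theta_y$ on the generic fiber. By the previous paragraph, $Z$ is the section defined by some $\Phi_N$, which is a contradiction.
\end{proof}

\subsection{A linear differential equation}\label{sec:setup}

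Let $F\in\Z_p[X,Y]$ have degree at most $d$, and let $G\in\Fb[X,Y]$ be an irreducible factor of $\ov F$ that does not divide $\ov F_X\ov F_Y$. We regard the partial derivatives $F_X$ and $F_Y$ as non-zero elements of $K$. Since $F_X\,\dd x+F_Y\,\dd y=0$, the polynomial $G$ involves both variables. \emph{Until the end of Section~\ref{sec:Stepanov}, we assume that $\theta_x\neq\theta_y$.}

A prime now denotes the derivation $\partial\coloneqq\dd/\dd x$. It extends uniquely to a separable closure $K^{\mathrm{sep}}$, and we have $\partial^p=0$, because $\partial^p$ is a derivation that kills $x$. The \emph{degree} of $f\in K$ is its number of poles, counted with multiplicity. We have $\deg f'\le2\deg f+O(1)$, and $|\ord_tf|\le\deg f$ if $f\ne0$.

Put $F^*\coloneqq(F(X^p,Y^p)-F(X,Y)^p)/p\in\Z_p[X,Y]$, and define the following elements of $K$:
\begin{gather*}
u\coloneqq F^*(x,y)+F_X^pJ_1(x)+F_Y^pJ_2(y),\\
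\mu_1\coloneqq F_X^p\lambda_1(x),\qquad \mu_2\coloneqq-F_Y^p\lambda_2(y)y'=F_XF_Y^{p-1}\lambda_2(y),\\
s_i\coloneqq-\frac{\mu_i'}{2\mu_i},\qquad R_i\coloneqq s_i'+s_i^2,\qquad\kappa\coloneqq-F_X^p.
\end{gather*}
Let $\calT\coloneqq\calS_p$ if $y$ is modular, and $\calT\coloneqq\calU_p$ if $y$ is toric. We call $(\xi,\eta)\in\calS_p\times\calT$ a \emph{good solution} if
$$
F(\xi,\eta)\equiv0\pmod{p^2},\qquad G(\ov\xi,\ov\eta)=0,\qquad(\ov F_X\ov F_Y)(\ov\xi,\ov\eta)\ne0,\qquad\ov\xi,\ov\eta\notin\{0,1728\}.
$$
A good solution reduces to a point $t\in C$ at which $x-x(t)$ is a uniformizer, $u$ is regular, and $\mu_1,\mu_2$ are units. Distinct good solutions give distinct points.

\begin{lemma}\label{lem:u}
The following are true.

\noindent
1) The function $u$ vanishes at the reduction of every good solution.

\noindent
2) We have $u'=\mu_1-\mu_2$ and $\partial^{p-1}\mu_1=\partial^{p-1}\mu_2=\kappa\ne0$.

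\noindent
3) The functions $u$, $\mu_i$, and $s_i$ have degree $O(p)$, while $R_1$ and $R_2$ have degree $O(1)$.
\end{lemma}

\begin{proof}
For a good solution, \eqref{eq:fixed} and Taylor's formula give
$$
F(\xi,\eta)\equiv F(\xi,\eta)^p+p\left(F^*(\xi,\eta)+F_X(\xi,\eta)^pJ_1(\xi)+F_Y(\xi,\eta)^pJ_2(\eta)\right)\pmod{p^2},
$$
which proves 1). Next, we have $F^*_X=X^{p-1}F_X(X^p,Y^p)-F^{p-1}F_X$, and similarly for $Y$. On $C$, this gives
$$
\dd u=F_X^p\lambda_1(x)\,\dd x+F_Y^p\lambda_2(y)\,\dd y=(\mu_1-\mu_2)\,\dd x.
$$
Moreover, $\partial^{p-1}\mu_1=F_X^p\,(\partial^pJ_1(x)+(p-1)!)=\kappa$, and $\partial^{p-1}(\mu_1-\mu_2)=\partial^pu=0$. This proves 2). Finally, we have $-2R_i=\Sigma(\mu_i)$, and the chain rule for the Schwarzian derivative gives
$$
\Sigma(\mu_1)=\Sigma(\lambda_1)(x)\qquad\text{and}\qquad\Sigma(\mu_2)=\Sigma(\lambda_2)(y)\,y'^2+\Sigma(y').
$$
Claim 3) now follows from Lemma~\ref{lem:J}.
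\end{proof}

Choose $v_i\in K^{\mathrm{sep}}$ with $v_i^2=1/\mu_i$. Then $v_i'=s_iv_i$ and $v_i''=R_iv_i$. Since $\mu_1\mu_2=F_X^{p+1}F_Y^{p-1}\Lambda_1(x)^2\Lambda_2(y)^2$ is a square, the product $v_1v_2$ lies in $K$. We let
$$
\bn\coloneqq\pmat{0&1\\0&0},\qquad A_i\coloneqq\pmat{0&1\\R_i&0},\qquad M_i\coloneqq\pmat{v_i&0\\v_i'&1/v_i}.
$$
Multiplying out, one finds that
\begin{equation}\label{eq:M}
M_i'=A_iM_i-\mu_iM_i\bn.
\end{equation}
The central object of the proof is the matrix
$$
\Psi\coloneqq M_1\pmat{1&u\\0&1}M_2^{-1}=v_1v_2\pmat{1&0\\s_1&1}\pmat{\mu_2&u\\0&\mu_1}\pmat{1&0\\-s_2&1}\in\SL_2(K).
$$

\begin{proposition}\label{prop:Psi}
The entries of $\Psi$ have degree $O(p)$, and we have
$$
\Psi'=A_1\Psi-\Psi A_2.
$$
At the reduction of a good solution, $\Psi$ is regular and its value is lower triangular.
\end{proposition}

\begin{proof}
By \eqref{eq:M}, we have $\Psi'-A_1\Psi+\Psi A_2=(u'-\mu_1+\mu_2)M_1\bn M_2^{-1}$. The upper right entry of $\Psi$ is $v_1v_2u$. All of the claims therefore follow from Lemma~\ref{lem:u}.
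\end{proof}

\subsection{Linear independence}

The next two lemmas show that the functions $s_i$ and $\mu_i$ behave like transcendental functions when they are compared with functions whose degree is a small multiple of $p$.

\begin{lemma}\label{lem:Riccati}
There is a constant $c_1=c_1(d)>0$ with the following property. Suppose that the $i$th coordinate is modular and that $1\le h\le c_1p$. If $Q\in K[T]$ is a non-zero polynomial of degree at most $2$ whose coefficients have degree at most $h$, then $Q(s_i)\ne0$, and $\ord_tQ(s_i)=O(h)$ for every $t\in C$.
\end{lemma}

\begin{proof}
We drop the index $i$. The roots of $Q$ have the form $\sigma=a\pm\sqrt b$, where $a,b\in K$ have degree $O(h)$. We work on the curve with function field $K(\sqrt b)$, and it suffices to prove both claims for $f\coloneqq\sigma-s$. On this curve, $\sigma$ and $\sigma'$ have degree $O(h)$. Furthermore, $\dd x$ has order $O(1)$ at each point, and so every logarithmic derivative has order at least $-O(1)$ at each point. This applies to $s$, and it gives $\ord f\ge-O(h)$.

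At all but $O(1)$ of the points of $C$ where the $i$th coordinate is a root of $\ov S$, the function $\mu$ has a double pole and $s$ has a simple pole. Hence $\deg s\gg p$, and so $f\ne0$ if $c_1$ is small enough. Now consider
$$
\Xi\coloneqq\sigma'+\sigma^2-R=f'+2sf+f^2.
$$
If $\Xi=0$, then $(\mu/f)'=\mu$, and so $\partial^{p-1}\mu=\partial^p(\mu/f)=0$. This contradicts Lemma~\ref{lem:u}. Thus $\Xi$ is a non-zero function of degree $O(h)$. Since $\Xi=f\cdot(f'/f+s+\sigma)$, we conclude that $\ord f\le\ord\Xi+O(h)\le O(h)$.
\end{proof}

\begin{lemma}\label{lem:independence}
There is a constant $c_2=c_2(d)>0$ with the following property. Let $Q_1,Q_2\in K[T]$ be polynomials of degree at most $2$ whose coefficients have degree at most $c_2p$. If
$$
\frac{Q_1(s_1)}{\mu_1}+\frac{Q_2(s_2)}{\mu_2}=0,
$$
then $Q_1=0$.
\end{lemma}

\begin{proof}
Put $h\coloneqq c_2p$ with $c_2\le c_1$, and suppose that $Q_1\ne0$. By Lemma~\ref{lem:Riccati}, the function $Q_1(s_1)$ is non-zero and has order $O(h)$ everywhere. Then $Q_2(s_2)$ is also non-zero, and it too has order $O(h)$ everywhere. Indeed, this follows from Lemma~\ref{lem:Riccati} if $y$ is modular, and from the fact that $s_2=\frac12(y'/y-y''/y')$ has bounded degree if $y$ is toric. Consequently, $\mu_1/\mu_2$ has order $O(h)$ everywhere. On the other hand, we have
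$$
\frac{\mu_1}{\mu_2}=\frac{(\dd y)^{p-1}/\lambda_2(y)}{(\dd x)^{p-1}/\lambda_1(x)}.
$$
Pulling back \eqref{eq:order} by the tame maps $x$ and $y$, we obtain
$$
\ord_t(\mu_1/\mu_2)=(p-1)(\theta_y(t)-\theta_x(t))+O(1).
$$
At a point where $\theta_x(t)\ne\theta_y(t)$, this is at least $p/6-O(1)$ in absolute value. For small $c_2$, we have a contradiction.
\end{proof}

\section{A zero estimate}\label{sec:zero}

We now bound the order of vanishing of a polynomial in the entries of $\Psi$. The argument follows the pattern of Shidlovskii's lemma \cite[Ch.~3]{Shidlovskii}. However, all of our functions lie in $K$, and so there is no algebraic independence to appeal to. We replace it by Lemma~\ref{lem:independence} and by the principle, due to Katz \cite{Katz82}, that the $p$-curvature preserves every horizontal subspace.

\subsection{The $p$-curvature}

Let $Z$ be the matrix of coordinate functions on $\SL_2$, and let $\calO_\nu\subset\Fb[\SL_2]$ be the space of polynomials of degree at most $\nu$ in its entries. We have $\dim\calO_\nu\asymp\nu^3$ for $\nu\ge1$. For $a,b\in\fsl_2(K)$, let $\calL_{a,b}$ be the $K$-linear derivation of $K[\SL_2]$ defined entrywise by
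$$
\calL_{a,b}Z=aZ-Zb.
$$
We let $\partial$ act on coefficients, and we put $\nabla\coloneqq\partial+\calL_{A_1,A_2}$. These derivations preserve $K\otimes\calO_\nu$. By Proposition~\ref{prop:Psi}, every $P\in K[\SL_2]$ satisfies
\begin{equation}\label{eq:chain}
P(\Psi)'=(\nabla P)(\Psi).
\end{equation}

\begin{lemma}\label{lem:curvature}
We have $\nabla^p=\kappa\calL_{N_1,N_2}$, where
$$
N_i\coloneqq M_i\bn M_i^{-1}=\frac1{\mu_i}\pmat{-s_i&1\\-s_i^2&s_i}.
$$
\end{lemma}

\begin{proof}
We extend scalars to $K^{\mathrm{sep}}$. The operator $\nabla^p$ is a derivation, and it is linear since $\partial^p=0$. Put $\widetilde Z\coloneqq M_1^{-1}ZM_2=\smat{z_1&z_2\\z_3&z_4}$. By \eqref{eq:M}, we have $\nabla\widetilde Z=\mu_1\bn\widetilde Z-\mu_2\widetilde Z\bn$, and in particular
$$
\nabla z_3=0,\qquad\nabla z_1=\mu_1z_3,\qquad\nabla z_4=-\mu_2z_3.
$$
Lemma~\ref{lem:u} then gives $\nabla^pz_3=0$, $\nabla^pz_1=\kappa z_3$, and $\nabla^pz_4=-\kappa z_3$. Applying $\nabla^p$ to $z_1z_4-z_2z_3=1$, we find that $\nabla^pz_2=\kappa(z_4-z_1)$. Hence $\nabla^p\widetilde Z=\kappa(\bn\widetilde Z-\widetilde Z\bn)$, which is the claim.
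\end{proof}

\subsection{The estimate}

Consider the $O(1)$ points that are poles of $x$, $R_1$, or $R_2$, or zeros of $\dd x$. Let $\fD$ be a sufficiently large bounded multiple of their sum, and let $L(e\fD)$ denote the Riemann--Roch space. Then $\deg\fD=O(1)$, $x\in L(\fD)$, and
\begin{equation}\label{eq:growth}
\nabla\left(L(e\fD)\otimes\calO_\nu\right)\subset L((e+1)\fD)\otimes\calO_\nu\qquad(e\ge0).
\end{equation}
At each point $t$ outside $\fD$, the function $x-x(t)$ is a uniformizer.

\begin{proposition}\label{prop:zero}
There is a constant $c_3=c_3(d)>0$ with the following property. Suppose that $1\le\nu\le c_3p^{1/6}$, and let $t$ be a point outside $\fD$ at which $\Psi$ is regular. Then every non-zero $P\in L(\nu^2\fD)\otimes\calO_\nu$ satisfies
$$
\ord_tP(\Psi)<p.
$$
In particular, $P(\Psi)\ne0$.
\end{proposition}

\begin{proof}
Let $V\subset K\otimes\calO_\nu$ be the $K$-span of all the $\nabla^iP$, and let $r\ll\nu^3$ be its dimension. Then $P,\nabla P,\dots,\nabla^{r-1}P$ is a basis of $V$. We take coordinates with respect to a basis of $\calO_\nu$. By \eqref{eq:growth}, the coordinates of these $r$ vectors lie in $L((\nu^2+r)\fD)$. Put
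$$
W\coloneqq P\wedge\nabla P\wedge\dots\wedge\nabla^{r-1}P\ne0.
$$

First, we show that $V$ is stable under $\calL_{a,0}$ for every $a\in\fsl_2(K)$. The derivation $\calL_{a,b}$ preserves $V$ if and only if
$$
\calL_{a,b}(\nabla^iP)\wedge W=0\qquad(0\le i<r).
$$
In coordinates, this is a system of linear equations $\ell_1(a)+\ell_2(b)=0$. Their coefficients lie in $L((r+1)(\nu^2+r)\fD)$, and so they have degree $O(\nu^6)$, which is at most $c_2p$ if $c_3$ is small. Since $V$ is stable under $\nabla^p$, Lemma~\ref{lem:curvature} shows that $(N_1,N_2)$ satisfies each equation. We have $\ell_i(N_i)=Q_i(s_i)/\mu_i$, where $Q_i(T)\coloneqq\ell_i\smat{-T&1\\-T^2&T}$. Lemma~\ref{lem:independence} gives $Q_1=0$, and hence $\ell_1=0$, as required.

Next, we find an element $P_0\in V$, regular at $t$, for which $P_0(\Psi)$ is a unit at $t$. Let $V_t\subset\calO_\nu$ be the space of values at $t$ of those elements of $V$ that are regular there. It is non-zero, and it is stable under the vector fields $\calL_{a,0}$ with $a\in\fsl_2(\Fb)$, which span every tangent space of $\SL_2$. Choose a non-zero $f\in V_t$ whose order of vanishing $o$ at $\Psi(t)\in\SL_2(\Fb)$ is minimal. We have $o\le2\nu<p$. To see this, translate $\Psi(t)$ to the identity, and note that $Z_{11}^\nu f$ is a non-zero polynomial of degree at most $2\nu$ in the local coordinates $Z_{11}-1$, $Z_{12}$, $Z_{21}$. If $o>0$, then the leading form of $f$ has a non-zero partial derivative, and so some $\calL_{a,0}f$ has order $o-1$. Therefore $o=0$, and $P_0$ exists.

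Finally, let $\omega$ be a non-zero coordinate of $W$. By Cramer's rule, $\omega P_0=\sum_{i<r}f_i\nabla^iP$, where the $f_i\in K$ are regular at $t$. Evaluating at $\Psi$ and using \eqref{eq:chain}, we obtain
$$
\omega\cdot P_0(\Psi)=\sum_{i<r}f_i\,\partial^i(P(\Psi)).
$$
It follows that $\ord_tP(\Psi)\le r+\ord_t\omega\ll\nu^6$, which is less than $p$ if $c_3$ is small.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main}--\ref{thm:companion}}\label{sec:proofs}

\subsection{Stepanov's method}\label{sec:Stepanov}

All four theorems follow from the next proposition.

\begin{proposition}\label{prop:count}
Let $F$ and $G$ be as in Section~\ref{sec:setup}, with $\theta_x\ne\theta_y$. Then the number of $(\xi,\eta)\in\calS_p\times\calT$ with $F(\xi,\eta)\equiv0\pmod{p^2}$ and $G(\ov\xi,\ov\eta)=0$ is $O_d(p^{5/6})$.
\end{proposition}

\begin{proof}
By B\'ezout's theorem, all but $O(1)$ of these pairs are good solutions whose reductions lie outside $\fD$. Let $\Omega\subset C$ be the set of these reductions. Put $\nu\coloneqq\lfloor c_3p^{1/6}\rfloor$ and $M\coloneqq\lfloor c_4\nu^2\rfloor$, where $0<c_4<1$ is chosen below. Fix a point $t_0$ outside $\fD$ at which $\Psi$ is regular, and put $x_0\coloneqq x(t_0)$. We consider functions
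$$
\Theta\coloneqq\sum_{0\le b<\nu}(x-x_0)^{pb}P_b(\Psi),
$$
where each $P_b\in\Fb[x]\otimes\calO_\nu$ has degree less than $\nu^2$ in $x$. The tuples $(P_b)$ form a vector space of dimension $\gg\nu^6$.

If $t\in\Omega$, then $x(t)\in\F_p$, and so $(x(t)-x_0)^p=x(t)-x_0^p$. By \eqref{eq:chain}, the value of $\partial^i\Theta$ at $t$ is therefore the value of $B_i(\Psi)$, where
$$
B_i\coloneqq\sum_{0\le b<\nu}(x-x_0^p)^b\,\nabla^iP_b.
$$
For $i<M$, we have $B_i\in L(3\nu^2\fD)\otimes\calO_\nu$ by \eqref{eq:growth}. We require that each of these $B_i$ vanish identically on the lower triangular subgroup of $\SL_2$. The restriction of $\calO_\nu$ to this subgroup is spanned by the $(\nu+1)^2$ monomials $Z_{11}^kZ_{21}^l$ with $l\ge0$ and $|k|+l\le\nu$. We have thus imposed $O(M\nu^4)$ linear conditions. If $c_4$ is small, then they have a non-zero solution $(P_b)$.

By Proposition~\ref{prop:Psi}, the matrix $\Psi(t)$ is lower triangular for $t\in\Omega$. Hence $\partial^i\Theta$ vanishes on $\Omega$ for $0\le i<M$. Since $M<p$, the function $\Theta$ vanishes to order at least $M$ at each point of $\Omega$. On the other hand, Proposition~\ref{prop:zero} shows that the $b$th term of $\Theta$ has order in $[pb,\,pb+p)$ at $t_0$ whenever $P_b\ne0$. These orders are distinct, and so $\Theta\ne0$. Finally, $\Theta$ is a polynomial of degree at most $p\nu$ in $x$ and of degree at most $\nu$ in the entries of $\Psi$, and so $\deg\Theta\ll p\nu$. We conclude that
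$$
\#\Omega\le\frac{\deg\Theta}{M}\ll\frac p\nu\ll p^{5/6}.\qedhere
$$
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and \ref{thm:mixed}}

In the remaining proofs we may assume that $p$ is large, since the other primes are absorbed by the implied constants. We use the fact that two coprime polynomials of bounded degree have $O(p^{n-2})$ common zeros in $\F_p^n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\ov F$ is a constant multiple of $\ov\Phi$, where $\Phi=X_i-\xi$ with $\xi\in\calS_p$, or $\Phi=\Phi_N(X_i,X_l)$. In the latter case $N\le d<p$. A point of $\calS_p^n$ at which $\Phi$ vanishes modulo $p$ is then a true zero of $\Phi$, because isogenies of ordinary elliptic curves lift to their canonical lifts. Write $F=c\Phi+pF_1$ with $c\in\Z_p^\times$. Every solution reduces to a common zero of $\ov\Phi$ and $\ov F_1$. Since $F$ is not special modulo $p^2$, the irreducible polynomial $\ov\Phi$ does not divide $\ov F_1$. Hence there are $O(p^{n-2})$ solutions.

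If $\ov F$ involves only one variable and is not of this form, then there are no solutions. We may therefore assume that $\ov F$ involves $X_1$ and $X_2$, and that it is not a multiple of any $\ov\Phi_N(X_1,X_2)$. For large $p$, the polynomials $\ov\Phi_N$ with $N\le d$ are irreducible, and so $\ov F$ is coprime to
$$
\ov F_{X_1}\cdot\ov F_{X_2}\cdot\prod_{N\le d}\ov\Phi_N(X_1,X_2).
$$
We discard the $O(p^{n-2})$ solutions at which this product vanishes. Now fix $\xi_3,\dots,\xi_n\in\calS_p$, and put $\widetilde F(X,Y)\coloneqq F(X,Y,\xi_3,\dots,\xi_n)$. The reduction of each remaining solution $(\xi_1,\xi_2)$ lies on one of at most $d$ irreducible factors $G$ of the reduction of $\widetilde F$. This factor divides neither partial derivative, and it is not a modular polynomial. By Lemma~\ref{lem:angles}, it has $\theta_x\ne\theta_y$. Proposition~\ref{prop:count} then gives $O(p^{5/6})$ solutions, and we sum over the at most $p^{n-2}$ choices of $\xi_3,\dots,\xi_n$.
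\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
For $p>d$, the polynomial $\ov F$ is coprime to $\ov F_X\ov F_Y$. We give $y$ the toric data. By Lemma~\ref{lem:angles}, Proposition~\ref{prop:count} applies to every irreducible factor of $\ov F$ over $\Fb$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:Heilbronn} and \ref{thm:companion}}

\begin{proof}[Proof of Theorem~\ref{thm:Heilbronn}]
For $c\in\Z/p^2\Z$, let $r(c)$ be the number of solutions of $\xi_1-\xi_2\equiv c$ in $\calS_p$. We have $r(0)\le p$, and $r(c)=0$ if $c$ is a non-zero multiple of $p$. For all other $c$, Theorem~\ref{thm:main} gives $r(c)\ll p^{5/6}$. As $\sum_cr(c)\le p^2$, we obtain
$$
\sum_{a\bmod p^2}|T_p(a)|^4=p^2\sum_{c\bmod p^2}r(c)^2\ll p^2\left(p^2+p^{5/6}\cdot p^2\right),
$$
which proves 1). It follows that $|T_p(a)|>p^{1-\varepsilon}$ for only $O(p^{5/6+4\varepsilon})$ classes $a$. Therefore, apart from $O(p^{5/6+5\varepsilon})$ classes $a$, we have $|T_p(ka)|\le p^{1-\varepsilon}$ for all $1\le k\le p^\varepsilon$. Claim 2) follows from the Erd\H{o}s--Tur\'an inequality.
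\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:companion}]
Write $f(t)\coloneqq j(E_t)=a(t)/b(t)$ with coprime $a,b\in\Z[t]$, and let $e\ge1$ be its degree. For large $p$, the reduction $\ov f$ also has degree $e$. We discard the $O(1)$ integers $t\in I$ with $\ov f(t)\in\{0,1728,\infty\}$. Let $\mathcal{A}$ be the set of remaining $t$ for which $p$ is a companion prime. By the Serre--Tate criterion (see \cite[\S17]{Gross}), if $t\in\mathcal{A}$, then $f(t)$ is congruent modulo $p^2$ to the $j$-invariant of the canonical lift of its reduction, which is an element of $\calS_p$.

For each integer $k$ with $|k|\le L$, we count the $t$ for which both $t$ and $t+k$ lie in $\mathcal{A}$. Suppose that the map $t\mapsto(\ov f(t),\ov f(t+k))$ is not birational onto its image. By L\"uroth's theorem, both coordinates then factor through a rational function of degree at least $2$. This function is tame, and so it has a finite ramification point. Hence $\ov k$ is a difference of two ramification points of $\ov f$. We exclude these $O(1)$ values of $k$, together with the multiples of $p$. They contribute $O(\#\mathcal{A})$ pairs.

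For any other $k$, let $F(X,Y)$ be the resultant of $a(t)-Xb(t)$ and $a(t+k)-Yb(t+k)$, regarded as polynomials of degree $e$ in $t$. Its reduction is non-zero, has bidegree at most $(e,e)$, and vanishes on the image curve, which has bidegree $(e,e)$. Thus $\ov F$ is absolutely irreducible, $C$ is the $t$-line, and $\theta_y(t)=\theta_x(t+k)$. By \eqref{eq:GB}, the set of $t\in\Fb$ with $\theta_x(t)\ne1$ is non-empty. It has $O(1)$ elements, and so it is not invariant under translation by $k$. Hence $\theta_x\ne\theta_y$, and Proposition~\ref{prop:count} applies. Each $t$ that we are counting gives a solution of $F\equiv0\pmod{p^2}$ in $\calS_p^2$, and each solution arises from $O(1)$ values of $t$. There are therefore $O(p^{5/6})$ such $t$. Summing over $k$, we find that
$$
(\#\mathcal{A})^2\ll\#\mathcal{A}+Lp^{5/6},
$$
and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Andre} Y. Andr\'e, \emph{Finitude des couples d'invariants modulaires singuliers sur une courbe alg\'ebrique plane non modulaire}, J. Reine Angew. Math. \textbf{505} (1998), 203--208.

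\bibitem{Buium} A. Buium, \emph{Geometry of $p$-jets}, Duke Math. J. \textbf{82} (1996), 349--367.

\bibitem{BP} A. Buium and B. Poonen, \emph{Relations among modular points on elliptic curves}, Duke Math. J. \textbf{147} (2009), 181--191.

\bibitem{DMO} Y. Deng, T. Matsusaka, and K. Ono, \emph{Eichler--Selberg relations for singular moduli}, arXiv preprint, June 2024.

\bibitem{Dwork} B. Dwork, \emph{$p$-adic cycles}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{37} (1969), 27--115.

\bibitem{Finotti} L. R. A. Finotti, \emph{Lifting the $j$-invariant: questions of Mazur and Tate}, J. Number Theory \textbf{130} (2010), 620--638.

\bibitem{Gross} B. H. Gross, \emph{A tameness criterion for Galois representations associated to modular forms (mod $p$)}, Duke Math. J. \textbf{61} (1990), 445--517.

\bibitem{Habegger} P. Habegger, \emph{The Tate--Voloch conjecture in a power of a modular curve}, Int. Math. Res. Not. IMRN (2014), 3303--3339.

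\bibitem{HB} D. R. Heath-Brown, \emph{An estimate for Heilbronn's exponential sum}, Analytic number theory, Vol. 2, Progr. Math. \textbf{139}, Birkh\"auser, 1996, 451--463.

\bibitem{HMR} S. Herrero, R. Menares, and J. Rivera-Letelier, \emph{$p$-adic distribution of CM points and Hecke orbits I: Convergence towards the Gauss point}, Algebra Number Theory \textbf{14} (2020), 1239--1290.

\bibitem{KZ} M. Kaneko and D. Zagier, \emph{Supersingular $j$-invariants, hypergeometric series, and Atkin's orthogonal polynomials}, Computational perspectives on number theory, AMS/IP Stud. Adv. Math. \textbf{7}, 1998, 97--126.

\bibitem{Katz73} N. M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Modular functions of one variable III, Lecture Notes in Math. \textbf{350}, Springer, 1973, 69--190.

\bibitem{Katz82} N. M. Katz, \emph{A conjecture in the arithmetic theory of differential equations}, Bull. Soc. Math. France \textbf{110} (1982), 203--239.

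\bibitem{Lang} S. Lang, \emph{Elliptic functions}, 2nd ed., Grad. Texts in Math. \textbf{112}, Springer, 1987.

\bibitem{Mitkin} D. A. Mit'kin, \emph{An estimate for the number of roots of some comparisons by the Stepanov method}, Mat. Zametki \textbf{51} (1992), 52--58.

\bibitem{Pila} J. Pila, \emph{O-minimality and the Andr\'e--Oort conjecture for $\C^n$}, Ann. of Math. (2) \textbf{173} (2011), 1779--1840.

\bibitem{Shidlovskii} A. B. Shidlovskii, \emph{Transcendental numbers}, de Gruyter Stud. Math. \textbf{12}, de Gruyter, 1989.

\bibitem{Stepanov} S. A. Stepanov, \emph{The number of points of a hyperelliptic curve over a finite prime field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{33} (1969), 1171--1181.

\bibitem{VW} J. F. Voloch and J. L. Walker, \emph{Euclidean weights of codes from elliptic curves over rings}, Trans. Amer. Math. Soc. \textbf{352} (2000), 5063--5076.

\bibitem{Zagier} D. Zagier, \emph{Traces of singular moduli}, Motives, polylogarithms and Hodge theory, Part I, International Press, 2002, 211--244.

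\end{thebibliography}

\end{document}
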